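\documentclass[12pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{example}[theorem]{Example}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\td}{\tilde d}
\setlist[enumerate,1]{label=(\roman*)}

\begin{document}

\title{Sylvester--Gallai theorems for hypersurfaces in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2014 Gupta conjectured that the Sylvester--Gallai theorem and its higher-dimensional versions extend from hyperplanes to hypersurfaces of bounded degree. This was known in codimension two, and in a restricted form for quadrics.

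We prove it for every codimension and every degree in characteristic zero. Among finitely many hypersurfaces of degree at most $d$ whose equations have large transcendence degree, some $k$ cross normally at a point lying on none of the others. The threshold is bounded by $(d+1)^2$ Knuth arrows. We also count such $k$-tuples and prove a colored version.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic zero and $R=K[x_1,\dots,x_N]$. An \emph{arrangement} is a finite set $F\subset R$ of nonconstant, squarefree, pairwise coprime polynomials of degree at most $d$. A tuple $(f_1,\dots,f_k)$ of its members is \emph{ordinary} if there is a point at which $f_1,\dots,f_k$ vanish with linearly independent differentials and no other member vanishes.

For linear forms, the Sylvester--Gallai theorem says that an ordinary pair exists once the rank is large enough. Ordinary $k$-tuples of linear forms were found by Hansen \cite{Han} and Bonnice--Edelstein \cite{BE} over $\mathbb R$, and by Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY} over $\mathbb C$; see also \cite{DSW}. Motivated by polynomial identity testing, Gupta \cite{Gup} proposed a series of nonlinear analogues. We state the problem for a single set with a weak hypothesis, so that it includes the variants in which one further member, or a bounded product of members, must lie in the radical.

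\begin{conjecture}[after Gupta]\label{conj}
Let $F$ be a finite set of pairwise nonproportional irreducible forms of degree at most $d$. Suppose that for any $k$ algebraically independent members $f_1,\dots,f_k$, the product of the other members lies in $\sqrt{(f_1,\dots,f_k)}$. Then $\trdeg F$ is bounded in terms of $k$ and $d$.
\end{conjecture}

For $k=2$, quadrics were treated by Shpilka \cite{Shp} and Peleg--Shpilka \cite{PS1}. All degrees were then treated by Oliveira--Sengupta \cite{OS}, for a single member in the radical, and by Garg--Oliveira--Sengupta \cite{GOS1}, for the product. For $k\ge3$ the closest result is that of Garg, Oliveira, Peleg and Sengupta \cite{GOPS}, which concerns quadrics and a single member in the radical. The recent rank bounds in \cite{GOSSS} are also for quadrics. To our knowledge no case with $k\ge3$ and $d\ge3$ was known.

Our starting point is the small subalgebra theorem of Ananyan and Hochster \cite{AH}, in the effective form due to Caviglia, Liang and Meng \cite{CLM}. A form of small strength is traded for forms of lower degree. Each trade decreases a dimension vector, and the whole process is estimated by Knuth arrows.

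Two things prevent a direct application. An arrangement has arbitrarily many members, so its dimension vector is unbounded. Moreover, almost all members may lie in a small subalgebra while the transcendence degree is carried by the few that remain. For the first problem, we give each member its own list of forms and run the process of \cite{CLM} on the \emph{average} dimension vector of the lists. Outside the resulting subalgebra, most tuples behave like polynomials in disjoint sets of variables, and an extra incidence forces a linear relation. For the second, we build a chain of subalgebras and take one member from each layer, beginning with the outermost.

The use of strong subalgebras, and of absolute factorization over them, in Sylvester--Gallai problems is due to \cite{OS,GOS1}. The iteration in Section 3 is modeled on regularity lemmas such as the one in \cite{GT}.

Throughout, $d\ge2$, $\td=d+1$, and $c$ is a constant depending only on $d$. For $k\ge2$ and $0<\varepsilon<1$ put
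\[
\lambda(k,\varepsilon)=\td\uparrow^{\td^{2}}\bigl(k+\lceil1/\varepsilon\rceil+c\bigr).
\]
An ordinary tuple violates the hypothesis of Conjecture \ref{conj}, so the conjecture follows from our first result.

\begin{headthm}(See Theorem \ref{main})\label{A}
Let $F$ be an arrangement with $n$ members and $\trdeg F\ge\lambda(k,\varepsilon)$. Then there are $f_1,\dots,f_{k-1}\in F$ such that $(f_1,\dots,f_{k-1},f)$ is ordinary for all but at most $\varepsilon n$ members $f$. In particular, $F$ has an ordinary $k$-tuple.
\end{headthm}

The second result shows that non-ordinary tuples can be common only when many members are concentrated in a subset of small transcendence degree. For recent results of this kind on ordinary lines, see \cite{KL}.

\begin{headthm}(See Theorem \ref{count})\label{B}
Every arrangement $F$ with $n$ members has a subset $F_0$ with $\trdeg F_0\le\lambda(k,\varepsilon)$ such that, among the $k$-tuples having at most one entry in $F_0$, at most $\varepsilon n^k$ are not ordinary.
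\end{headthm}

Gupta's colored conjecture concerns $k$ sets of hypersurfaces such that a point lying on members of $k-1$ of the sets lies on a member of the remaining one. As quoted in \cite{PS2}, it predicts that the union has bounded transcendence degree. This fails even for disjoint sets (Example \ref{sharp}). The following is what remains true.

\begin{headthm}(See Theorem \ref{color})\label{C}
Let $k\ge3$ and let $F_1,\dots,F_k$ be disjoint subsets of an arrangement. Let $Z_i$ be the union of the hypersurfaces in $F_i$, and suppose that no point lies on exactly $k-1$ of the $Z_i$. Then three of the $F_i$ have transcendence degree at most $\lambda(k,\frac12)$, or two of them have at most $\lambda(k,\frac12)$ elements.
\end{headthm}

For $k=3$ this should be compared with \cite{PS2} and \cite{GOS2}. The main theorem of \cite{GOS2} bounds the span of all three sets. Example \ref{sharp}(i) satisfies the definition in the introduction of the arXiv version of that paper and has unbounded span, so the second alternative in Theorem \ref{C} is needed there as well. Our proofs do not use \cite{GOS2}.

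We do not evaluate $c$, and we do not expect our bounds to be close to optimal. The only lower bound we give is $(k-1)(d+1)$, in Example \ref{lower}.

Section 2 fixes notation and states the results we quote. Section 3 decomposes a whole family of polynomials at once. Section 4 treats the members outside a subalgebra and those inside it. Section 5 proves Theorems \ref{A} and \ref{B}, and Section 6 proves Theorem \ref{C}.

\section{Notation}

This section collects the definitions and the outside results used later. None of our bounds depends on $K$ or $N$.

\begin{notations}
\begin{enumerate}
\item A \emph{sequence} $u$ is a finite sequence of forms of degrees between $1$ and $d$. Its length is $|u|$. Its dimension vector in $\mathbb N^d$ counts its forms of each degree. We order $\mathbb N^d$ lexicographically, comparing the highest degree first, and write $|\delta|$ for the sum of the coordinates of $\delta$.
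\item A sequence is \emph{prime} if it is a regular sequence generating a prime ideal. By homogeneity, every subsequence of a prime sequence is prime, in any order. The empty sequence is prime.
\item $V(\cdot)$ denotes a zero set. The degree of a closed set is the sum of the degrees of its irreducible components. We use B\'ezout's inequality $\deg(Y\cap Z)\le\deg Y\deg Z$ from \cite{Hei}.
\item $\Phi^{\circ j}$ is the $j$-th iterate of $\Phi$. Put $T_1(x)=\td^{\,x}$ and $T_{\ell+1}(x)=T_\ell^{\circ x}(1)$, so that $T_\ell(x)=\td\uparrow^\ell x$. A function on the positive integers has \emph{level} $\ell\ge1$ if it is bounded by $T_\ell^{\circ j}$ for some $j$ depending only on $d$. We take all such functions to be increasing, with $\Phi(x)\ge x$.
\end{enumerate}
\end{notations}

The functions of level $\ell$ include $x^x$ and are closed under sums, products and composition. The inequality $T_\ell^{\circ j}(x)\le T_{\ell+1}(x+j)$ shows that if $\Phi$ has level $\ell$, then
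\begin{equation}\label{level}
x\mapsto\Phi^{\circ x}(x)\ \text{ has level }\ell+1,\qquad\text{and}\qquad\Phi(x)\le T_{\ell+1}(x+c).
\end{equation}

\begin{definition}
A sequence $y$ is \emph{$a$-strong modulo} a sequence $w$ if there is no relation
\[
\sum_i\alpha_iy_i+\sum_j\beta_jw_j=g_1h_1+\dots+g_ah_a
\]
in which the forms on the left have a common degree, the $\alpha_i\in K$ are not all zero, $\beta_j\in K$, and $g_l,h_l$ are forms of lower positive degree or zero. If $w$ is empty, we call $y$ \emph{$a$-strong}.
\end{definition}

If $w$ is $a$-strong and $y$ is $a$-strong modulo $w$, then $(w,y)$ is $a$-strong.

\begin{theorem}[{\cite[Theorem A]{AH}, \cite[Theorem 6.3]{CLM}}]\label{AH}
There is a function $A$ of level $\ell_0=d^2-d-1$ such that every $A(t)$-strong sequence of length at most $t$ is prime.
\end{theorem}

Indeed, by \cite{CLM} one obtains an $R_2$-sequence with $A(t)=4t+3$ for $d=2$, and with $A(t)=t-1+d\uparrow^{d^2-d-1}3\uparrow(3t+2)$ for $d\ge3$. The next lemma is standard; compare \cite[Section 2]{AH}.

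\begin{lemma}\label{flat}
Let $u$ be a prime sequence of length $t$.
\begin{enumerate}
\item $K[u]$ is a polynomial ring, and $R$ is free over it with a basis containing $1$.
\item Prime ideals of $K[u]$ extend to prime ideals of $R$. The map $u:K^N\to K^t$ is surjective, and preimages of irreducible closed sets are irreducible.
\item Every element of $R$ that is algebraic over $K(u)$ lies in $K[u]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds for every regular sequence of forms. Let $K[u]\to\kappa$ be a map to a field, sending $u$ to $\alpha$. Filtered by degree, the ring $R\otimes_{K[u]}\kappa=\kappa[x]/(u-\alpha)$ has associated graded ring $\kappa[x]/(u)$. This is a domain because $K$ is algebraically closed, so $R\otimes_{K[u]}\kappa$ is a domain.

For a prime $\mathfrak p$ of $K[u]$, freeness embeds $R/\mathfrak pR$ in such a domain. This proves (ii). For (iii), take $\kappa=\overline{K(u)}$. An element algebraic over $K(u)$ becomes a scalar in $R\otimes_{K[u]}\kappa$, so its coordinates at the basis elements other than $1$ vanish.
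\end{proof}

\begin{definition}
Let $u$ be a prime sequence.
\begin{enumerate}
\item Sets of polynomials $B_1,\dots,B_r$ are \emph{independent over $u$} if there are sequences $y_1,\dots,y_r$ such that $B_i\subset K[u,y_i]$ and $(u,y_1,\dots,y_r)$ is prime. We identify a polynomial with a one-element set.
\item Let $H$ be a finite set of nonzero polynomials. A tuple $(f_1,\dots,f_r)$ is \emph{$H$-ordinary over $u$} if $V(f_1,\dots,f_r)$ has an irreducible component $W$ with the following properties: $df_1,\dots,df_r$ are linearly independent at a general point of $W$; no member of $H\setminus\{f_1,\dots,f_r\}$ vanishes on $W$; and no nonzero element of $K[u]$ vanishes on $W$.
\end{enumerate}
\end{definition}

In (ii) the empty tuple always qualifies, with $W=K^N$. Members of $H$ lying in $K[u]$ may be ignored, and the property persists if $K[u]$ is replaced by a subalgebra $K[u_0]$. When $H$ is the whole arrangement we say \emph{ordinary over $u$}. For empty $u$ this is the notion in the introduction.

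\begin{theorem}[\cite{DSW}]\label{DSW}
Let $P\subset\mathbb C^e$ be finite and $0<\eta\le1$. Call a line \emph{special} if it contains at least three points of $P$. If for every $p\in P$ at least $\eta(|P|-1)$ other points of $P$ lie on special lines through $p$, then the affine span of $P$ has dimension at most $12/\eta$.
\end{theorem}

A finitely generated field of characteristic zero embeds in $\mathbb C$. Hence the theorem applies to finite subsets of a projective space over any field of characteristic zero, and bounds the dimension of their linear span by $12/\eta+1$.

\section{One decomposition for a whole family}

We first isolate, in the form we need, the estimate for iterated decompositions from \cite[Sections 4.3 and 5]{CLM}.

\begin{lemma}\label{descent}
For every $\Phi$ of level $\ell$ there is $\Phi^*$ of level $\ell+d$ with the following property. Suppose that $\delta^0>\delta^1>\cdots$ in $\mathbb N^d$, and that positive integers $x_i$ satisfy $|\delta^i|\le x_i$ and $x_{i+1}\le\Phi(x_i)$. Then the chain is finite and $x_i\le\Phi^*(x_0)$ for all $i$.
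\end{lemma}

\begin{proof}
The chain is finite because the order is a well-ordering. Define
\[
\Phi_0(x)=x,\qquad\Phi_e(x)=(\Phi_{e-1}\circ\Phi)^{\circ x}\bigl(\Phi_{e-1}(x)\bigr).
\]
By \eqref{level}, $\Phi_e$ has level $\ell+e$. Consider a stretch of the chain that starts with the value $x$ and along which the coordinates of degree above $e$ are constant. We claim that all its values are at most $\Phi_e(x)$. For $e=0$ the stretch has one term. For $e>0$ the $e$-th coordinate drops at most $x$ times, and the claim for $e-1$ applies between drops. Take $\Phi^*=\Phi_d$.
\end{proof}

\begin{lemma}\label{relative}
For every $\Theta$ of level $\ell$ there is $\Theta'$ of level $\ell+d$ with the following property. Given a sequence $u$ and a set $B$ of at most $s$ polynomials of degree at most $d$, there are an integer $x$ with $s\le x\le\Theta'(s)$ and a sequence $w$ such that $|w|\le x$, $B\subset K[u,w]$, and $w$ is $\Theta(x)$-strong modulo $u$.
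\end{lemma}

\begin{proof}
Start with $x=ds$, and let $w$ consist of the homogeneous components of positive degree of the elements of $B$. Suppose that $w$ is not $\Theta(x)$-strong modulo $u$. Then some form in $w$ is a polynomial in $u$, the other forms of $w$, and at most $2\Theta(x)$ forms of lower degree. Replace it by these forms, and replace $x$ by $x+2\Theta(x)$. The dimension vector of $w$ decreases, so Lemma \ref{descent} applies.
\end{proof}

In the next theorem the bounds do not depend on the size of the family.

\begin{theorem}\label{decomp}
There is a function $M_0$ of level $d^2+2d-1$ with the following property. Let $m_0\ge1$, and let $F$ and $B_0$ be sets of polynomials of degree at most $d$ with $|F|=n$ and $|B_0|\le m_0$. Then there are an integer $m$ with $m_0\le m\le M_0(m_0)$, a prime sequence $u$ with $|u|\le m$ and $B_0\subset K[u]$, and a partition
\[
F\setminus K[u]=G\sqcup E,\qquad|E|\le n/m_0,
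\]
such that the following holds with $\theta=(md)^{-3m}$.
\begin{itemize}
\item[$(*)$] For every set $B$ of at most $m$ polynomials of degree at most $d$ and every $0\le r\le m$, there are at most $\theta n^r$ tuples $(f_1,\dots,f_r)\in G^r$ for which $B,f_1,\dots,f_r$ are not independent over $u$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $b$ be the function $\Theta'$ given by Lemma \ref{relative} for $\Theta(x)=A(2x)$. Put
\[
\Psi(m)=\max\bigl\{A(2b(s)),\ b(s)+s,\ m(md)^{3m}\bigr\},\qquad\text{where }s=m^2+m.
\]
Then $\Psi$ has level $\ell_0+d$. The function $\Psi'$ given by Lemma \ref{relative} has level $\ell_0+2d$.

We maintain an integer $m\ge m_0$, a sequence $u$, and a sequence $y_f$ for each $f\in F$. They satisfy $|u|\le m$, $|y_f|\le m$, $B_0\subset K[u]$ and $f\in K[u,y_f]$. Initially $m=dm_0$, and $u$ and $y_f$ consist of the homogeneous components of positive degree of $B_0$ and of $f$. One round has three steps.

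\emph{Step 1.} Apply Lemma \ref{relative} to the forms of $u$, modulo the empty sequence. This enlarges $K[u]$ and replaces $m$ by an integer between $m$ and $\Psi'(m)$, after which $u$ is $\Psi(m)$-strong.

\emph{Step 2.} Start with $E=\emptyset$ and an empty sequence $w^*$. Suppose there is a sequence $w$ with $|w|\le\Psi(m)$ such that $y_f$ fails to be $\Psi(m)$-strong modulo $(u,w)$ for more than $n/\Psi(m)$ members $f\notin E$. Add those members to $E$ and append $w$ to $w^*$. Repeat as long as possible. There are at most $\Psi(m)$ repetitions, so $|w^*|\le\Psi(m)^2$. If now $|E|\le n/m_0$, stop.

\emph{Step 3.} Otherwise there is a degree $e$ such that, for at least $n/(dm_0)$ members $f\in E$, the failure is witnessed by a relation of degree $e$. Append $w^*$ to $u$. For each such $f$, use the relation to replace one form of degree $e$ in $y_f$ by at most $2\Psi(m)$ forms of lower degree. Replace $m$ by $4\Psi(m)^2$ and begin a new round.

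To bound this process, let $N_e$ be the total number of forms of degree $e$ in all the $y_f$, and set
\[
\mu=\bigl(\lfloor dm_0N_e/n\rfloor\bigr)_{1\le e\le d}\in\mathbb N^d.
\]
(If $n=0$, the process stops in the first round.) We have $|\mu|\le dm^2$. Step 3 lowers $\mu_e$ by at least one and leaves the higher coordinates unchanged. In each round, $dm^2$ grows by a function of level $\ell_0+2d$. By Lemma \ref{descent} the process stops, and the final $m$ is bounded by a function of $m_0$ of level $\ell_0+3d=d^2+2d-1$.

Remove the members of $K[u]$ from $E$, and put $G=F\setminus(K[u]\cup E)$. It remains to prove $(*)$. Given $B$, Lemma \ref{relative} provides $x$ with $s\le x\le b(s)$ and a sequence $w$ of length at most $x$ that is $A(2x)$-strong modulo $u$ and satisfies $B\subset K[u,w]$.

Choose $f_1,\dots,f_r\in G$ in succession. The sequence $(w,y_{f_1},\dots,y_{f_{i-1}})$ has length at most $b(s)+s\le\Psi(m)$. Since Step 2 has ended, $y_{f_i}$ is $\Psi(m)$-strong modulo this sequence and $u$, for all but $n/\Psi(m)$ choices of $f_i$. So, apart from at most $rn^r/\Psi(m)\le\theta n^r$ tuples, the sequence $(u,w,y_{f_1},\dots,y_{f_r})$ is $A(2x)$-strong. Its length is at most $x+s\le2x$, so it is prime by Theorem \ref{AH}. The case $r=0$ also shows that $u$ is prime.
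\end{proof}

\section{Reduction steps}

We now construct ordinary tuples, first from members outside $K[u]$ and then by adjoining a member of $K[u]$.

\subsection{Points in projective space}
Let $P$ be a finite subset of a projective space over a field of characteristic zero. A tuple of points of $P$ is \emph{elementary} if it is linearly independent and its span contains no other point of $P$. The pruning argument below comes from \cite{BDWY}.

\begin{lemma}\label{linear}
Let $Q\subset P$ with $|P|\le n$, and let $L$ be a positive integer. Suppose that every linear subspace of dimension at most $L$ contains at most $n/L$ points of $Q$. Then at most $41r^2n^r/L$ tuples in $Q^r$ are not elementary.
\end{lemma}

\begin{proof}
We may assume $Q\ne\emptyset$, so that $n\ge L$. For $L\ge r+11$ we prove the bound $41\binom r2n^r/(L-r+2)$. This suffices, because the lemma is trivial for $L<41r^2$. The case $r=1$ is clear.

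Let $r=2$ and $\eta=13/L$. Repeatedly delete a point that is joined by special lines to fewer than $\eta n$ other points of the current set. Each deletion destroys fewer than $3\eta n$ ordered pairs lying on special lines: fewer than $2\eta n$ contain the point, and fewer than $\eta n$ others lie on a three-point line through it. By Theorem \ref{DSW}, the final set spans a space of dimension at most $12/\eta+1\le L$. It therefore contains at most $n/L$ points of $Q$. Including the diagonal, the number of non-elementary pairs in $Q^2$ is at most
\[
3\eta n^2+(n/L)^2+n\le41n^2/L.
\]

Let $r\ge3$. Fix $p\in Q$ and project $P\setminus\{p\}$ from $p$. The points $q\in Q$ with $(p,q)$ elementary have distinct images, and these images satisfy the hypothesis with $L-1$ in place of $L$. A tuple $(p,q_2,\dots,q_r)$ is elementary if every $(p,q_i)$ is elementary and the images of $q_2,\dots,q_r$ form an elementary tuple. By induction, the number of exceptions is at most
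\[
\frac{41(r-1)n^r}{L}+\frac{41\binom{r-1}2n^r}{L-r+2}\le\frac{41\binom r2n^r}{L-r+2}.\qedhere
\]
\end{proof}

\subsection{Members outside the subalgebra}

\begin{proposition}\label{outside}
In Theorem \ref{decomp}, suppose that $F$ is an arrangement. For $1\le r\le m$, at most $43r^2d^rn^r/m$ tuples in $G^r$ fail to be ordinary over $u$.
\end{proposition}

\begin{proof}
\emph{Step 1: the generic fiber.} Let $t=|u|$, let $\alpha_1,\dots,\alpha_t$ be indeterminates, and put
\[
K'=\overline{K(\alpha)},\qquad O=K'[x_1,\dots,x_N]/(u-\alpha).
\]
Filter $O$ by degree. Then $\gr O=K'[x]/(u)$ is a domain, so the units of $O$ are scalars. Suppose that $(u,y)$ is prime. It remains prime over $K'$. By Lemma \ref{flat}, $K'[y]$ is a polynomial subring of $O$ whose primes extend to primes of $O$. Moreover $\gr O$ is free over $K'[y]$, and the filtration of $O$ restricts to the weighted degree on $K'[y]$.

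By $(*)$ with $r=0$, any two members of $F$ lie in a common ring $K[u,y]$ of this kind. They remain squarefree and coprime in $K'[y]$, by Gauss's lemma and because the characteristic is zero. Hence each member of $F\setminus K[u]$ is a product in $O$ of at most $d$ distinct prime elements of degree at most $d$, and different members have no common prime factor. If a member lies in $K[u,y]$ with $(u,y)$ prime, then its prime factors lie in $K'[y]$. Let $P$ be the set of all these prime factors, up to scalars. We have $|P|\le dn$. For each $f\in G$ fix a prime factor $p_f$.

\emph{Step 2: independent tuples.} Let $f_1,\dots,f_j\in F\setminus K[u]$ be independent over $u$, and let $p_i$ be a prime factor of $f_i$. The $p_i$ are irreducible polynomials in disjoint sets of variables over the algebraically closed field $K'$. Therefore:
\begin{enumerate}[label=(\alph*)]
\item the ideal $(p_1,\dots,p_j)O$ is prime of height $j$;
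\item the leading forms of the $p_i$ form a regular sequence in $\gr O$, so each element of degree $e$ in this ideal can be written as $\sum a_ip_i$ with $\deg(a_ip_i)\le e$.
\end{enumerate}

If this ideal contains no other element of $P$, then $(f_1,\dots,f_j)$ is ordinary over $u$. To see this, take a general $K'$-point of its zero set. By (a), the differentials of $u,p_1,\dots,p_j$ are independent there, and no other element of $P$ vanishes there. So the $f_i$ vanish, the differentials of $u,f_1,\dots,f_j$ are independent, and all other members of $F$ are nonzero. These conditions are defined over $K$, so some $K$-point satisfies them. The component of $V(f_1,\dots,f_j)$ through that point is as required.

We also need the following statement.
\begin{itemize}
\item[$(\dagger)$] Suppose that $\deg p_j\le\deg p_i$ for all $i$. Let $q\in(p_1,\dots,p_j)O$ be a prime factor of a member $h$ such that $f_1,\dots,f_{j-1},h$ are independent over $u$. Then $q$ is a $K'$-linear combination of $p_1,\dots,p_j$.
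\end{itemize}
By (a), the ideals $(p_1,\dots,p_{j-1},q)\subset(p_1,\dots,p_j)$ are primes of the same height, so they are equal. Write $p_j$ in terms of $p_1,\dots,p_{j-1},q$ as in (b). The coefficient of $q$ is nonzero, so $\deg q\le\deg p_j$. Now write $q$ in terms of $p_1,\dots,p_j$ as in (b). All the coefficients must be scalars, which proves $(\dagger)$.

\emph{Step 3: regular tuples.} Call a tuple of members of $G$ \emph{regular} if it is independent over $u$ and the corresponding tuple of primes $p_f$ is elementary in $P\subset\mathbb P(O)$. This property passes to subtuples and to permutations.

Consider a $K'$-subspace of $O$ of dimension at most $m$. The points $p_f$ in it are spanned by factors of a set $B$ of at most $m$ members. If $B,f$ are independent over $u$, then $p_f$ is not in this span, since it is n...onstant and involves different variables. By $(*)$, the subspace contains at most $\theta n\le dn/m$ of the points $p_f$. Lemma \ref{linear} and $(*)$ now show that at most
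\[
41r^2(dn)^r/m+n^r/m
\]
tuples in $G^r$ are not regular.

\emph{Step 4: counting the rest.} Write $p_i=p_{f_i}$. Call a regular tuple $(f_1,\dots,f_j)$ \emph{critical} if $p_j$ has the least degree and some $q\in P\setminus\{p_1,\dots,p_j\}$ lies in $(p_1,\dots,p_j)$ but not in $(p_1,\dots,p_{j-1})$. Suppose that a regular tuple is not ordinary over $u$. By Step 2, after ordering it by decreasing degree of the $p_i$, some initial segment is critical.

For a critical tuple, let $h$ be the member divisible by $q$. By $(\dagger)$ and regularity, $f_1,\dots,f_{j-1},h$ are not independent over $u$. By $(*)$ with $B=\{h\}$, there are thus at most $d\theta n^j$ possibilities for $(f_1,\dots,f_{j-1},q)$.

Fix one of them. Each $f_j$ that completes it to a critical tuple gives a minimal prime $(p_1,\dots,p_j)$ of $(p_1,\dots,p_{j-1},q)$. By B\'ezout's inequality there are at most $d^{t+j}$ minimal primes. Two different choices $f_j,f_j'$ cannot give the same prime. Otherwise $(\dagger)$, with $h=f'_j$, would put $p_{f_j'}$ in the span of $p_1,\dots,p_j$, contrary to regularity.

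So there are at most $d^{2m+1}\theta n^j$ critical $j$-tuples. The number of regular $r$-tuples that are not ordinary over $u$ is therefore at most $r\cdot r!\,d^{2m+1}\theta n^r\le n^r/m$. Adding the count from Step 3 completes the proof.
\end{proof}

\subsection{Adjoining a member of the subalgebra}

\begin{proposition}\label{inside}
Let $u_0,u$ be prime sequences with $K[u_0]\subset K[u]$, and put $t=|u|$. Let $C$ and $H$ be subsets of an arrangement, with $C\subset K[u]\setminus K[u_0]$. Let $(f_1,\dots,f_r)$ be a tuple from the arrangement that is $H$-ordinary over $u$. Let $H'$ be the set of $h\in H\setminus K[u]$ for which $\{f_1,\dots,f_r\}$ and $h$ are not independent over $u$. Then $(f_1,\dots,f_r,f)$ is $H$-ordinary over $u_0$ for all but at most
\[
d^{r+1}|H'|+(t+r+1)d^{t+r+1}
\]
members $f\in C$.
\end{proposition}

\begin{proof}
We may assume $C\ne\emptyset$, so $t\ge1$. Let $W$ be a component as in the definition. It has degree at most $d^r$, and the map $u:W\to K^t$ is dominant.

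For $f\in C$ choose an irreducible factor $\varphi_f\in K[u]$ of $f$ that is not in $K[u_0]$. Irreducible elements of $K[u_0]$ are prime in $R$, so $\varphi_f$ divides no nonzero element of $K[u_0]$. The irreducible hypersurfaces $Y_f=V(\varphi_f)\subset K^t$ are distinct.

We claim that $u(W)\cap Y_f$ is dense in $Y_f$ for all but $d^{t+r}$ members $f$. Take a general line $\mathcal L\subset K^t$. Each exceptional $Y_f$ meets $\mathcal L$ in a point outside $u(W)$, and these points are distinct. The set $W\cap u^{-1}(\mathcal L)$ has degree at most $d^{t+r}$ and dominates $\mathcal L$. Cutting it with general hyperplanes gives an irreducible curve of degree at most $d^{t+r}$ that dominates $\mathcal L$. This curve has at most $d^{t+r}$ places at infinity, so its image omits at most that many points of $\mathcal L$. The claim follows.

For every other $f$, choose a component $Z_f$ of $W\cap V(\varphi_f)$ that dominates $Y_f$. The $Z_f$ are distinct subvarieties of codimension one in $W$. No nonzero element of $K[u_0]$ vanishes on $Z_f$.

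Since the characteristic is zero, the differentials of $u,f_1,\dots,f_r$ are independent at a general point of $W$. Let $J$ be a maximal minor of their Jacobian matrix that does not vanish on $W$. By B\'ezout's inequality, $J$ vanishes on at most $(t+r)d^{r+1}$ of the $Z_f$, and each $h\in H'\setminus\{f_1,\dots,f_r\}$ vanishes on at most $d^{r+1}$ of them. Discard these $f$ as well. The total number discarded is within the stated bound.

Let $f$ be a remaining member. It is squarefree as a polynomial in $u$, so at a general point of $Z_f$ its differential is a nonzero combination of the $du_i$. As $J\ne0$ there, the differentials of $f_1,\dots,f_r,f$ are independent. In particular $Z_f$ is a component of $V(f_1,\dots,f_r,f)$.

Finally, suppose that some $h\in H\setminus\{f_1,\dots,f_r,f\}$ vanishes on $Z_f$. Then $h\notin H'$. If $h\in K[u]$, then $\varphi_f$ divides $h$. Otherwise there is a prime sequence $(u,w,y)$ with $f_1,\dots,f_r\in K[u,w]$ and $h\in K[u,y]$. By Lemma \ref{flat}(ii), $Z_f$ is the preimage under $(u,w,y)$ of a set $Z\times K^{|y|}$, where $Z\subset K^{t+|w|}$ dominates $Y_f$. Thus $h$ vanishes on $Y_f\times K^{|y|}$, and again $\varphi_f$ divides $h$. Both cases contradict the coprimality of $f$ and $h$.
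\end{proof}

\section{Upper bounds in terms of Knuth arrows}

Put $M(x)=2M_0(x)^2d^{2M_0(x)}$. This function has level $d^2+2d-1$. By Theorem \ref{decomp} and Lemma \ref{flat}(iii), a set of polynomials of degree at most $d$ and transcendence degree at most $x$ lies in $K[u]$ for some prime sequence $u$ with $|u|\le M(x)$. The results of Section 4 combine as follows.

\begin{proposition}\label{layer}
Let $0<\varepsilon<1$ and $m_0\ge50k^2d^k/\varepsilon$. Let $F$ be an arrangement with $n$ members, and let $u_0$ be a prime sequence with $|u_0|\le m_0$. Then there is a prime sequence $u$, with $K[u_0]\subset K[u]$ and $|u|\le M(m_0)$, such that:
\begin{enumerate}
\item for $1\le r\le k$, at most $\varepsilon n^r$ of the $r$-tuples from $F\setminus K[u]$ fail to be ordinary over $u$;
\item if $n\ge M(m_0)$, $r<k$, and $(f_1,\dots,f_r)\in F^r$ is ordinary over $u$, then $(f_1,\dots,f_r,f)$ is ordinary over $u_0$ for all but at most $\varepsilon n$ members $f\in(F\cap K[u])\setminus K[u_0]$.
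\end{enumerate}
\end{proposition}

\begin{proof}
Apply Theorem \ref{decomp} with $B_0=u_0$, and note that $k\le m_0\le m$. At most $rn^r/m_0$ tuples have an entry in $E$. Proposition \ref{outside} then bounds the exceptions in (i) by $44k^2d^kn^r/m_0$.

For (ii), apply Proposition \ref{inside} with $H=F$. By $(*)$ we have $|H'|\le|E|+\theta n\le2n/m_0$. Since $n\ge2m^2d^{2m}$, the number of exceptions is at most $2d^kn/m_0+2md^{2m}\le3d^kn/m_0$.
\end{proof}

\begin{proposition}\label{exist}
Let $m_0\ge50k^2(4d)^k$ and $0\le r\le k$. If $u_0$ is a prime sequence with $|u_0|\le m_0$ and $F$ is an arrangement with $\trdeg F\ge2M^{\circ r}(m_0)$, then $F$ has an $r$-tuple that is ordinary over $u_0$.
\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. The set $F'=F\setminus K[u_0]$ has $n\ge\trdeg F-m_0\ge M(m_0)$ members, and it suffices to find a tuple that is $F'$-ordinary over $u_0$. Apply Proposition \ref{layer} to $F'$ with $\varepsilon=4^{-k}$.

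If at least $n/2$ members of $F'$ lie outside $K[u]$, part (i) gives the tuple. Otherwise more than $n/2$ of them lie in $K[u]\setminus K[u_0]$. By induction, with $M(m_0)$ in place of $m_0$, there is an $(r-1)$-tuple of $F$ that is ordinary over $u$. Its entries lie outside $K[u]$, hence in $F'$, and part (ii) extends it.
\end{proof}

For the next two theorems set
\[
\varepsilon'=(\varepsilon/4)^k,\qquad m_0=\lceil50k^2d^k/\varepsilon'\rceil,\qquad\lambda_0=2M^{\circ k}(m_0).
\]
The number $m_0$ is bounded by a function of level $1$ in $k+\lceil1/\varepsilon\rceil$. By \eqref{level}, $\lambda_0$ is bounded by a function of level $d^2+2d$. Hence $\lambda_0\le\lambda(k,\varepsilon)$ for a suitable $c$.

\begin{theorem}\label{main}
Let $F$ be an arrangement with $n$ members and $\trdeg F\ge\lambda_0$. Then some $(k-1)$-tuple is completed to an ordinary $k$-tuple by all but at most $\varepsilon n$ members.
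\end{theorem}

\begin{proof}
We have $n\ge M(m_0)$. Apply Proposition \ref{layer} with $\varepsilon'$ and with $u_0$ empty, and put $D=F\setminus K[u]$. By part (ii), it is enough to find a $(k-1)$-tuple that is ordinary over $u$ and that at most $\varepsilon n/2$ members of $D$ fail to complete.

If $|D|\le\varepsilon n/2$, any tuple given by Proposition \ref{exist} for $u$ will do. Otherwise $D^{k-1}$ has more than $(\varepsilon n/2)^{k-1}$ elements. By part (i), at most $\varepsilon'n^{k-1}$ of them are not ordinary over $u$, and at most $(2\varepsilon'/\varepsilon)n^{k-1}$ of them have more than $\varepsilon n/2$ failures in $D$. Since $\varepsilon'+2\varepsilon'/\varepsilon<(\varepsilon/2)^{k-1}$, a suitable tuple remains.
\end{proof}

\begin{theorem}\label{count}
Every arrangement $F$ with $n$ members has a subset $F_0$ with $\trdeg F_0\le\lambda_0$ such that at most $\varepsilon n^k$ of the $k$-tuples with at most one entry in $F_0$ are not ordinary.
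\end{theorem}

\begin{proof}
If $n<M(m_0)$, take $F_0=F$. Otherwise take $u$ as in the preceding proof and put $F_0=F\cap K[u]$. By Proposition \ref{layer}(i), there are at most $\varepsilon'n^k$ exceptions with no entry in $F_0$.

Now fix the position of a single entry from $F_0$. At most $\varepsilon'n^{k-1}$ choices of the other entries fail to be ordinary over $u$. By part (ii), each remaining choice has at most $\varepsilon'n$ bad completions. The total number of exceptions is at most $(2k+1)\varepsilon'n^k\le\varepsilon n^k$.
\end{proof}

\begin{corollary}
Let $F$ be an arrangement without an ordinary $k$-tuple. For a suitable $c$, the dimension of the linear span of $F$ is at most $\lambda(k,\frac12)$. The same bound holds for the projective dimension of $R/I$ whenever $I$ is generated by members of $F$.
\end{corollary}

\begin{proof}
By Theorem \ref{main} with $\varepsilon=\frac12$, we have $F\subset K[u]$ for a prime sequence $u$ with $|u|\le M(\lambda_0)$. The span has dimension at most $\binom{|u|+d}{d}$. The projective dimension is at most $|u|$, by flatness and Hilbert's syzygy theorem. Both bounds have level $d^2+2d$ in $k$.
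\end{proof}

\begin{example}\label{lower}
Consider $x_1,\dots,x_{d+1}$ together with $g=\sum_i\prod_{j\ne i}x_j$. If two of these polynomials vanish at a point, then at least two variables vanish there. So $g$ vanishes too, and $dg$ is a combination of the differentials of the vanishing variables. It follows that $k-1$ copies of this arrangement, in disjoint sets of variables, have no ordinary $k$-tuple. Their transcendence degree is $(k-1)(d+1)$.
\end{example}

\section{Colored arrangements}

With several colors we may choose which one to avoid. The following procedure uses up the more numerous colors first and avoids the one that is left.

\begin{proposition}\label{rainbow}
There is a function $\Lambda$ of level $d^2+2d$ with the following property. Let $k\ge2$, let $u_0$ be a prime sequence with $|u_0|\le s$, and let $F_1,\dots,F_k$ be disjoint subsets of an arrangement. Suppose that $\trdeg F_i\ge\Lambda(k+s)$ for all $i$, with at most one exception, and that the exceptional set lies in $K[u_0]$. Then there are an index $j$ and members $f_i\in F_i$, for $i\ne j$, forming a tuple that is $F_j$-ordinary over $u_0$. If there is an exceptional set, it is $F_j$.
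\end{proposition}

\begin{proof}
Put $\beta=1/(4kd^k)$ and $\varepsilon=\frac12(4k+2k/\beta)^{-k}$. Enlarge $s$, by a function of level $1$ in $k$, so that $s\ge50k^2d^k/\varepsilon$. Define
\[
\Gamma_1=M,\qquad\Gamma_l(x)=\Gamma_{l-1}\bigl(M(x+2k\Gamma_{l-1}(x))\bigr),\qquad\gamma=\Gamma_k(s).
\]
With $\Phi(x)=M(3x^2)$, induction gives $\Gamma_l(x)\le\Phi^{\circ(2^l-1)}(x)$ for $x\ge k$. So $\gamma$ has level $d^2+2d$ in $k+s$. Choose $\Lambda$ of that level with
\begin{equation}\label{large}
\Lambda(k+s)-\gamma>\max\bigl\{2k\gamma/\beta,\ 4k(\gamma+k)d^{\gamma+k}\bigr\}.
\end{equation}

\emph{Step 1: marking the colors.} We maintain a set $I$ of unmarked colors, an integer $x$, and a prime sequence $u$ with $|u|\le x$. Initially all colors are unmarked, $x=s$ and $u=u_0$. While $l=|I|\ge2$, put
\[
n=\sum_{i\in I}|F_i\setminus K[u]|,\qquad a=2\Gamma_{l-1}(x).
\]
For each $i\in I$, remove from $F_i\setminus K[u]$ disjoint \emph{blocks} of $a$ algebraically independent members for as long as possible. Let $S_i$ be the union of these blocks. The remainder has transcendence degree less than $a$. There are two cases.
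\begin{enumerate}
\item Some $S_i$ has at least $\beta n/k$ members. Mark one such color $i$ as \emph{wide} and record $S_i$. Leave $u$ and $x$ unchanged.
\item Otherwise choose a prime sequence $u'$ of length at most $x'=M(x+ka)$ such that $K[u']$ contains $u$ and all the remainders. At most $\beta n$ members of the unmarked colors lie outside $K[u']$. So some color $i\in I$ has at least $n/(2k)$ members in $K[u']\setminus K[u]$. Mark it as \emph{narrow}, and replace $(u,x)$ by $(u',x')$.
\end{enumerate}

The quantity $\Gamma_{|I|}(x)$ never increases. Hence $x\le\gamma$ and $a\le2\gamma$ throughout. At every step some unmarked color is not exceptional, so $n$ exceeds the right side of \eqref{large}. An exceptional color is never marked.

Let $j$ be the color left at the end, and let $u^*,x^*$ be the final values of $u,x$. Every block of a wide color has at least $2M(x^*)$ members, again because $\Gamma_{|I|}(x)$ never increases.

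\emph{Step 2: the wide colors.} We find one member of each wide color so that the resulting tuple is $F_j$-ordinary over $u^*$. If there is no wide color, take the empty tuple. Otherwise put $H=F_j\setminus K[u^*]$, and let $n^*$ be the least size of a recorded set $S_i$. Then $n^*\ge\beta|H|/k$ and $n^*\ge2\gamma$.

For each wide color choose a union of blocks $S_i'\subset S_i$ with $n^*\le|S_i'|\le2n^*$. The arrangement $F'=H\cup\bigcup S_i'$ has at most $(2k+k/\beta)n^*$ members. Apply Proposition \ref{layer} to $F'$ and $u^*$, with $m_0=x^*$. This gives a prime sequence $v$ with $|v|\le M(x^*)$. At most half of each block lies in $K[v]$.

If there are $r$ wide colors, then at least $(n^*/2)^r>\varepsilon|F'|^r$ tuples take one member from each $S_i'\setminus K[v]$. By part (i) of that proposition, one of them is $F'$-ordinary over $v$. It is therefore $F_j$-ordinary over $u^*$.

\emph{Step 3: the narrow colors.} Go through the narrow steps in reverse order. Consider one that passed from $u$ to $u'$ and marked the color $i$. The tuple constructed so far is $F_j$-ordinary over $u'$. Apply Proposition \ref{inside} to $K[u]\subset K[u']$, with $H=F_j$ and $C=(F_i\cap K[u'])\setminus K[u]$. Here $|H'|\le\beta n$, so by \eqref{large} the number of exceptions is at most
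\[
d^k\beta n+(\gamma+k)d^{\gamma+k}<n/(2k)\le|C|.
\]
We can therefore adjoin a member of $F_i$ and obtain a tuple that is $F_j$-ordinary over $u$. At the end we reach $u_0$.
\end{proof}

\begin{theorem}\label{color}
Let $k\ge3$, and let $F_1,\dots,F_k$ be disjoint subsets of an arrangement such that no point lies on exactly $k-1$ of the unions $Z_i$. For a suitable $c$, three of the sets have transcendence degree at most $\lambda(k,\frac12)$, or two of them have at most $\lambda(k,\frac12)$ elements.
\end{theorem}

\begin{proof}
Order the sets so that the numbers $t_i=\trdeg F_i$ are nondecreasing. By hypothesis, there is no $F_j$-ordinary tuple with one member from each of the other sets. Proposition \ref{rainbow}, with $u_0$ empty, gives $t_1<\Lambda(k)$. Next choose a prime sequence $u_0$ of length at most $M(t_1+1)$ with $F_1\subset K[u_0]$. The same proposition gives $t_2<\Lambda(k+M(t_1+1))$.

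Choose a prime sequence $u$ of length at most $s=M(t_1+t_2+1)$ with $F_1\cup F_2\subset K[u]$. If $t_3<\Lambda(k+s)$, then the first three sets have bounded transcendence degree.

Otherwise apply Proposition \ref{rainbow} to $F_2,\dots,F_k$ and $u$. It gives a tuple $(f_3,\dots,f_k)$, with $f_i\in F_i$, that is $F_2$-ordinary over $u$. It is also $F_1$-ordinary over $u$, since $F_1\subset K[u]$. Apply Proposition \ref{inside} with $u_0$ empty, $C=F_1$ and $H=F_2$, so that $H'=\emptyset$. By hypothesis every member of $F_1$ is an exception, and hence $|F_1|\le(s+k)d^{s+k}$. By symmetry the same bound holds for $|F_2|$.

All these bounds have level $d^2+2d$ in $k$, and \eqref{level} finishes the proof.
\end{proof}

\begin{example}\label{sharp}
Let $x,y,z_1,z_2,\dots$ be variables. For $i\ge4$, let $F_i$ consist of $x+iy$ and arbitrarily many new variables. We complete this in two ways.
\begin{enumerate}
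\item Take $F_1=\{x\}$, $F_2=\{y\}$ and $F_3=\{x^3+y^3+xyz_j:1\le j\le n\}$.
\item Take for $F_1,F_2,F_3$ arbitrarily large disjoint sets of linear forms in $x,y$, pairwise nonproportional and not proportional to any of the forms $x+iy$ above.
\end{enumerate}
In both cases, a point on $k-1$ of the unions lies on two of $Z_1,Z_2,Z_3$. This forces $x=y=0$, so the point lies on all $k$ unions. In (i) only two sets have bounded transcendence degree. In (ii) only three do, and all the sets may be arbitrarily large. So for $d\ge3$ neither alternative in Theorem \ref{color} can be dropped, and the numbers two and three cannot be increased.
\end{example}

\end{document}
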